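\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{first}{Theorem \ref{thm:flow}}
\newtheorem*{second}{Theorem \ref{thm:count}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\sD}{\mathsf D}
\newcommand{\sV}{\mathsf V}
\newcommand{\sF}{\mathsf F}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Cum}{Cum}
\DeclareMathOperator{\Norm}{Norm}
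\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sch}{Sch}

\title[CLT for mapping tori and the curve graph]{Central Limit Theorems for volumes of mapping tori and distances in the curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We order the pseudo-Anosov conjugacy classes of a closed surface of genus $g\ge2$ by entropy, and prove that the hyperbolic volume of the mapping torus and the stable translation length on the curve graph are asymptotically Gaussian, with positive variance. We prove the same for the curve graph distance to a random simple closed geodesic of length at most $L$, which is the higher genus counterpart of the Gaussian law for the Euclidean algorithm, and for mapping classes in large Teichm\"uller balls. The proofs combine a cumulant estimate, derived from the spectral gap of the $\SL_2(\R)$-action on quadratic differentials, with geometric inflexibility and a weighted equidistribution theorem for mapping classes.
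\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Choose a fraction $p/q\in[0,1]$ uniformly among those with $q\le L$. By a theorem of Hensley \cite{Hen}, the number of steps of the Euclidean algorithm for $(p,q)$ is asymptotically Gaussian, with mean and variance proportional to $\log L$. Baladi and Vall\'ee \cite{BV} extended this to other algorithms. These include the nearest integer algorithm, which computes the distance from $\infty$ to $p/q$ in the Farey graph up to a bounded error. Fractions are the simple closed curves on a torus, and the Farey graph is its curve graph. It is therefore natural to look for such laws in higher genus.

Let $S$ be a closed oriented surface of genus $g\ge2$ and put $h=6g-6$. Let $\Gamma$ be the mapping class group, taken modulo the hyperelliptic involution if $g=2$. It acts on the Teichm\"uller space $(\cT,d)$, on the curve graph $(\cC,d_\cC)$, and on the cone $\MF$ of measured foliations, where it preserves the Thurston measure $\nu$. The entropy $\ell(\phi)$ of a pseudo-Anosov element $\phi$ is the logarithm of its dilatation. We denote by $\cP(R)$ the set of pseudo-Anosov conjugacy classes in $\Gamma$ of entropy at most $R$. The basic counting problems in this setting are solved by the following three theorems.

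\begin{thm}[Mirzakhani \cite{Mir}]\label{thm:Mir}
For every essential simple closed curve $\gamma_0$ there is $c_0>0$ such that, vaguely on $\MF$,
\[
\nu_L:=L^{-h}\sum_{\gamma\in\Gamma\gamma_0}\delta_{\gamma/L}\longrightarrow c_0\,\nu\qquad\text{as }L\to\infty .
\]
\end{thm}

\begin{thm}[{Athreya, Bufetov, Eskin and Mirzakhani \cite[Theorems 1.2 and 2.9]{ABEM}}]\label{thm:ABEM}
Let $X_0\in\cT$. The number of $\phi\in\Gamma$ with $d(X_0,\phi X_0)\le R$ is asymptotic to a positive multiple of $e^{hR}$. The projective foliations giving the directions of the segments $[X_0,\phi X_0]$ equidistribute with respect to a measure in the class of $\nu$.
\end{thm}

\begin{thm}[Eskin and Mirzakhani \cite{EM}]\label{thm:EM}
As $R\to\infty$, we have $|\cP(R)|\sim e^{hR}/(hR)$.
\end{thm}

We are interested in the distribution of geometric invariants of the objects being counted. For a pseudo-Anosov element $\phi$, we consider the volume $\vol(M_\phi)$ of its hyperbolic mapping torus\footnote{If $g=2$, the two lifts of $\phi$ have the same square, so they give the same volume.} and its stable translation length
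\[
\tau(\phi)=\lim_{n\to\infty} d_\cC(\gamma_0,\phi^n\gamma_0)/n .
\]
Kin, Kojima and Takasawa \cite{KKT} studied the ratio of volume to entropy, and Kojima and McShane \cite{KM} proved that $\vol(M_\phi)\le3\pi|\chi(S)|\,\ell(\phi)$. The ratio has no positive lower bound. The geometry of $M_\phi$ for a typical class in $\cP(R)$ was investigated by Baik, Gekhtman and Hamenst\"adt \cite{BGH}.

More is known when $\phi$ is produced by a random walk. Rivin \cite{Riv} studied the statistics of the resulting mapping tori, and Viaggi \cite{Via} proved a law of large numbers for their volumes. Horbez \cite{Hor} and Mathieu and Sisto \cite{MS} proved Central Limit Theorems for the displacement in $\cT$ and in $\cC$. Along Lebesgue typical Teichm\"uller geodesics, the curve graph distance grows linearly, see \cite{DDM,GMT}. For counting measures on groups there are the Central Limit Theorems of Calegari and Fujiwara \cite{CF} and of Gekhtman, Taylor and Tiozzo \cite{GTT}. They require the elements to be enumerated by paths in a finite graph, and do not apply to the orderings above. To our knowledge, the fluctuations of the volume and of the curve graph distance had not been determined for any of these orderings.

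\subsection{First main result: Limit distribution along Teichm\"uller geodesics}

For $X,Y\in\cT$, let $\sD(X,Y)$ be the largest distance in $\cC$ between a shortest closed geodesic of $X$ and one of $Y$. Let $\sV(X,Y)$ be the renormalized volume of the quasi-Fuchsian manifold $QF(X,Y)$. It differs from the volume of the convex core by a bounded amount. Throughout, $\sF$ stands for either $\sD$ or $\sV$.

Let $\pi:\cQ^1\to\cT$ be the bundle of unit area quadratic differentials and $g_t$ the Teichm\"uller flow. Let $\mu_\cX$ be the Masur--Veech probability measure on $\cX=\Gamma\backslash\cQ^1$. We consider the functions on $\cX$ given by
\[
\sF_t(q):=\sF(\pi q,\pi g_tq),\qquad t\ge0 .
\]
We write $\Norm_\sigma$ for the centered normal law of variance $\sigma^2$.

\begin{first}[first main result]
For $\sF\in\{\sD,\sV\}$ there are $\lambda_\sF>0$ and $\sigma_\sF>0$, depending only on $g$, such that $(\sF_t-\lambda_\sF t)/\sqrt t$ converges in distribution to $\Norm_{\sigma_\sF}$ under $\mu_\cX$. Moreover, for almost every $q$ and every $\varepsilon>0$,
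\[
\sF_t(q)=\lambda_\sF t+O_{q,\varepsilon}(t^{\frac12+\varepsilon})\qquad\text{as }t\to\infty.
\]
\end{first}

\paragraph{\textbf{Outline of Section \ref{sec:flow}}}
The function $\sF_t$ is not an ergodic integral of a smooth observable, but it is approximately additive in $t$. For $\sD$ this is due to Masur and Minsky. For $\sV$ we deduce it from the inflexibility estimates of Brock and Bromberg \cite{BB} (Proposition \ref{prop:inflex}).

The contribution of the future changes by a bounded amount along stable horocycles, and that of the past does so along unstable horocycles. Together with the spectral gap, this is enough to decorrelate all their powers (Lemma \ref{lem:mixed}). We then apply the method of cumulants, which was used for exponentially mixing actions in \cite{BG}, through a dyadic recursion like the one of \cite{MS} for random walks. The variance is positive because otherwise $\sF$ would be a multiple of $d$ up to a bounded error. We prove this by time reversal for $\sD$, and by harmonicity on Teichm\"uller discs for $\sV$.

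\subsection{Second main result: Limit distribution in the counting problems}

\begin{second}[second main result]
With the same constants, the following limits hold in distribution.
\begin{enumerate}
\item If $[\phi]$ is uniform in $\cP(R)$ and $R\to\infty$, then
\[
\frac{\vol(M_\phi)-\lambda_\sV\,\ell(\phi)}{\sqrt{\ell(\phi)}}\to\Norm_{\sigma_\sV},
\qquad
\frac{\tau(\phi)-\lambda_\sD\,\ell(\phi)}{\sqrt{\ell(\phi)}}\to\Norm_{\sigma_\sD}.
\]
\item Fix $X_0\in\cT$ and an essential simple closed curve $\gamma_0$. If $\gamma$ is uniform among the curves in $\Gamma\gamma_0$ of hyperbolic length at most $L$ on $X_0$ and $L\to\infty$, then
\[
\frac{d_\cC(\gamma_0,\gamma)-\lambda_\sD\log L}{\sqrt{\log L}}\to\Norm_{\sigma_\sD}.
\]
\item If $\phi$ is uniform in $\{\phi\in\Gamma:d(X_0,\phi X_0)\le R\}$ and $R\to\infty$, then
\[
\frac{\sF(X_0,\phi X_0)-\lambda_\sF R}{\sqrt R}\to\Norm_{\sigma_\sF}.
\]
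\end{enumerate}
\end{second}

\begin{remark}\leavevmode
\begin{enumerate}
\item There are finitely many topological types of curves, so part (2) also holds for the set of all simple closed geodesics. The proof applies to any continuous homogeneous length function on $\MF$ that is positive away from $0$.
\item The renormalized volume may be replaced everywhere by the volume of the convex core.
\item The passage to counting uses compactness, and it gives no rate of convergence.
\end{enumerate}
\end{remark}

\paragraph{\textbf{Outline of Section \ref{sec:count}}}
We first show that the Gaussian limit is independent of both endpoints of the geodesic segment. Arana-Herrera and Forni \cite{AHF} developed such mixing limit theorems in general, and they refer to work of Arana-Herrera and Honaryar on the homology of simple closed curves. We then adapt the unfolding argument of Margulis and Roblin \cite{Mar,Rob}. The rescaled mapping classes $e^{-t}\phi$, viewed as self-maps of $\MF$, equidistribute on the set of maps of rank one, and they still do so after a weight is inserted (Proposition \ref{prop:weighted}). This gives part (3). Part (1) requires in addition a closing lemma and a comparison of $\vol(M_\phi)$ with $\sV(X_0,\phi X_0)$. For part (2) we apply Theorem \ref{thm:Mir} at a fixed large scale near the far end of each segment.

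\section{CLT along Teichm\"uller geodesics}\label{sec:flow}

This section is devoted to the following theorem.

\begin{thm}\label{thm:flow}
For $\sF\in\{\sD,\sV\}$ there are $\lambda_\sF,\sigma_\sF>0$ such that $(\sF_t-\lambda_\sF t)/\sqrt t\to\Norm_{\sigma_\sF}$ under $\mu_\cX$. For almost every $q$ and every $\varepsilon>0$, we have $\sF_t(q)=\lambda_\sF t+O_{q,\varepsilon}(t^{1/2+\varepsilon})$ as $t\to\infty$.
\end{thm}

Implied constants may depend on $g$ and on the order of the moment under consideration. The symbols $\E$, $\Cov$ and $\|\cdot\|_p$ refer to $\mu_\cX$.

\subsection{Distances, volumes and dynamics on moduli space}

The group $G=\SL_2(\R)$ acts on $\cQ^1$, commuting with $\Gamma$, and $d(\pi q,\pi aq)=\log\|a\|$ for $a\in G$. The measure $\mu_\cX$ is $G$-invariant and has full support. We write
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\quad
n^+_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
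n^-_x=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Then $\pi\circ w=\pi$ and
\[
g_tn^\pm_xg_{-t}=n^\pm_{e^{\pm2t}x},\quad wg_t=g_{-t}w,\quad wn_x^+=n^-_{-x}w,\quad w=n^+_{-1}n^-_1n^+_{-1}.
\]
The flow $g_t$ is mixing \cite{Mas,Vee}, and the horocycle flows are ergodic by the Mautner phenomenon. We use the spectral gap in the following form.

\begin{thm}[Avila and Resende \cite{AR}, after \cite{AGY,Rat}]\label{thm:AR}
Let $\partial_\theta$ be the derivative along $\SO(2)$. There is $\kappa\in(0,1]$ such that, for $u\ge0$ and $f_1,f_2\in L^2(\cX)$ with $\partial_\theta f_j\in L^2(\cX)$,
\[
|\Cov(f_1,f_2\circ g_u)|\ll e^{-\kappa u}\prod_{j=1,2}\big(\|f_j\|_2+\|\partial_\theta f_j\|_2\big).
\]
\end{thm}

By Masur and Minsky \cite{MM}, the graph $\cC$ is hyperbolic and of infinite diameter. The map taking $X$ to its shortest curves is coarsely Lipschitz, and it sends Teichm\"uller geodesics to uniform unparametrized quasi-geodesics. Hence there is $B>0$ with
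\begin{equation}\label{eq:Dadd}
|\sD_{s+t}-\sD_s-\sD_t\circ g_s|\le B\qquad(s,t\ge0).
\end{equation}

The function $\sV$ is smooth and symmetric, and we normalize it to vanish on the diagonal. Let $\Sch_X(Y)$ be the holomorphic quadratic differential on $X$ that measures the difference between the projective structure induced by $QF(X,Y)$ and the Fuchsian one. We need the following facts.

\begin{enumerate}
\item[(V1)] The difference between $\sV(X,Y)$ and the volume of the convex core is bounded in terms of $g$, and $\sV(X,Y)$ is at most a constant times the Weil--Petersson distance from $X$ to $Y$ \cite{Sch,Bri}.
\item[(V2)] The derivative of $\sV(\cdot,Y)$ along a Beltrami differential $\dot X$ is a fixed multiple of $\operatorname{Re}\int_X\Sch_X(Y)\dot X$ \cite{KS,KM}. By Nehari's bound, $\sV$ is therefore Lipschitz for $d$ in each variable.
\item[(V3)] The $1$-form $X\mapsto\Sch_X(Y)-\Sch_X(Y')$ is holomorphic, because the quasi-Fuchsian projective structure depends holomorphically on $X$, see \cite{McM00}. Hence $\sV(\cdot,Y)-\sV(\cdot,Y')$ is pluriharmonic.
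\item[(V4)] If $\phi$ is pseudo-Anosov, then $\sV(X,\phi^nX)/n\to\vol(M_\phi)$ \cite{KM,BB16}.
\end{enumerate}
In both cases $\sF$ is thus Borel, symmetric, $\Gamma$-invariant, bounded below, and bounded on the diagonal, and it satisfies
\begin{equation}\label{eq:lip}
|\sF(X,Y)-\sF(X',Y')|\ll1+d(X,X')+d(Y,Y').
\end{equation}

\subsection{Approximate additivity of the volume}

The next proposition is a form of the Schwarzian inflexibility of \cite[Section 6]{BB}. We need constants that do not depend on the injectivity radius, so we derive it from the following $L^2$ estimates.

A bounded Beltrami differential $\mathfrak b$ on the Riemann sphere has a \emph{visual extension} $\eta$, which is a harmonic strain field on $\mathbb H^3$, see \cite[Appendix B]{McM96} and \cite[Section 5]{BB}. The construction commutes with M\"obius maps. The tensor $\eta(p)$ is a fixed nonzero multiple of the average of $\mathfrak b$, regarded as a field of traceless symmetric tensors, over the visual sphere at $p$. Put $e(\eta)=\|\eta\|^2+\|D\eta\|^2$. If $|\mathfrak b|\le1$, then $e(\eta)^{1/2}$ at $p$ is at most a constant times the visual measure of $\supp\mathfrak b$.

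\begin{thm}[{Brock and Bromberg \cite[Lemmas 3.2, 3.5, Theorems 3.6, 3.7, Corollary 1.4]{BB}}]\label{thm:BB}\leavevmode
\begin{enumerate}
\item Let $N$ be a complete hyperbolic $3$-manifold with compact smooth boundary and $\eta$ a harmonic strain field with $\int_Ne(\eta)<\infty$. Then
\[
\int_{\{p\,:\,d(p,\partial N)\ge r\}}e(\eta)\le e^{-2r}\int_Ne(\eta)\le e^{-2r}\int_{\partial N}e(\eta).
\]
\item A harmonic strain field on a ball of radius $1$ in $\mathbb H^3$ centered at $p$ satisfies $\|\eta(p)\|^2\ll\int\|\eta\|^2$, the integral being over the ball.
\item There are $c_1,C_1>0$, depending only on $g$, such that the two boundary components of the convex core of $QF(X,Y)$ are at distance at least $c_1\sD(X,Y)-C_1$.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:inflex}
There is $c>0$ such that any two unit speed Teichm\"uller geodesics $X(s)$ and $Y(t)$ satisfy
\[
|\partial_s\partial_t\sV(X(s),Y(t))|\ll e^{-c\,\sD(X(s),Y(t))}.
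\]
\end{prop}

\begin{proof}
Fix $X=X(s)$ and $Y=Y(t)$. Let $\Omega_X,\Omega_Y$ be the components of the domain of discontinuity of $QF(X,Y)$, and $\delta$ the distance between the boundary components of the convex core. The tangent vector of $Y(t)$ lifts to an invariant Beltrami differential $\mathfrak b$ with $|\mathfrak b|\le1$ that vanishes outside $\Omega_Y$. By the standard formula for the derivative of the Bers embedding, the derivative of $\Sch_X(Y(t))$ lifts to $\psi(z)\,dz^2$, where
\[
\psi(z)=-\frac6\pi\int\frac{\mathfrak b(\zeta)}{(\zeta-z)^4}\,dA(\zeta),\qquad z\in\Omega_X .
\]
By (V2) and Theorem \ref{thm:BB}(3), it suffices to prove that $\int_X|\psi|\ll e^{-\delta/3}$.

The visual extension $\eta$ of $\mathfrak b$ descends to $QF(X,Y)$. Let $E$ be the component of the complement of the core that faces $X$. The boundary component of the core that faces $Y$ has area $2\pi|\chi(S)|$. Pushing it slightly outwards and smoothing it, we obtain a surface $\Sigma$ of area at most $2\pi|\chi(S)|+1$. Let $N$ be the side of $\Sigma$ that contains the core and $E$.

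From a point of $E$ at distance $r$ from the core, $\Omega_Y$ has visual measure $O(e^{-2r})$. The area of the set of such points grows like $e^{2r}$. Hence $\int_Ne(\eta)<\infty$. Since $d(E,\Sigma)\ge\delta$, Theorem \ref{thm:BB}(1) gives
\begin{equation}\label{eq:energy}
\int_E\|\eta\|^2\ll e^{-2\delta}.
\end{equation}

Let $z\in\Omega_X$. Normalize so that $z=0$, the limit set contains $\infty$, and the limit set is at Euclidean distance $1$ from $0$. Then $\Omega_X$ contains the unit disc. By Koebe's theorem its hyperbolic density at $0$ is at least $1/2$. The hyperbolic norm of $\psi$ at $z$ is therefore at most $4|\psi(0)|$, and $|\psi(0)|\le6$.

The visual sphere at $(0,1)\in\mathbb H^3$ is identified with the Riemann sphere by stereographic projection. The function $f=\bar\zeta/(1+|\zeta|^2)$ is then the restriction of a complex valued linear form on the tangent space. The value of $\eta(0,1)$ on this form is a fixed nonzero multiple of
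\[
\int\big(\mathfrak b\,f_\zeta^2+\bar{\mathfrak b}\,f_{\bar\zeta}^2\big)\,dA=\int\frac{\mathfrak b\,\bar\zeta^4+\bar{\mathfrak b}}{(1+|\zeta|^2)^4}\,dA .
\]
We rescale by $r\in(0,1]$ and use that $\mathfrak b$ vanishes on the unit disc. This gives
\[
r^{-2}\|\eta(0,r)\|\gg\Big|\int\frac{\mathfrak b\,\bar\zeta^4+r^4\bar{\mathfrak b}}{(r^2+|\zeta|^2)^4}\,dA\Big|=\frac\pi6|\psi(0)|+O(r^2).
\]

Suppose that $X$ has injectivity radius at least $\varepsilon$ at $z$, where $\varepsilon\le1/2$, and take $r=\varepsilon/10$. The disc $|\zeta|<\varepsilon/3$ lies in the hyperbolic $\varepsilon$-ball of $\Omega_X$ about $0$, so it is disjoint from its translates. The half-space above it therefore embeds in $E$, and it contains the unit ball about $(0,r)$. By \eqref{eq:energy} and Theorem \ref{thm:BB}(2),
\[
|\psi(0)|\ll\varepsilon^{-2}e^{-\delta}+\varepsilon^2 .
\]
By the collar lemma, the remaining points of $X$ form a set of area $O(\varepsilon)$. Hence $\int_X|\psi|\ll\varepsilon^{-2}e^{-\delta}+\varepsilon$, and we choose $\varepsilon=\frac12e^{-\delta/3}$.
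\end{proof}

Let $x_r=\pi g_rq$. By \eqref{eq:Dadd}, we have $\sD(x_{-s},x_t)\ge\sD_s(wq)+\sD_t(q)-B$. We integrate Proposition \ref{prop:inflex} for the geodesics $x_{-s}$ and $x_t$ over a rectangle with a corner at the origin. Together with \eqref{eq:Dadd}, this gives, for all $q$ and all $s,t\ge0$,
\begin{equation}\label{eq:defect}
|\sF_{s+t}(g_{-s}q)-\sF_s(g_{-s}q)-\sF_t(q)|\le\Xi_\sF(q),
\end{equation}
where, for a suitable constant $C$,
\begin{equation}\label{eq:Xi}
\Xi_\sD=B,\qquad\Xi_\sV(q)=C\,Z(q)Z(wq),\qquad Z(q)=\int_0^\infty e^{-c\,\sD_t(q)}\,dt .
\end{equation}
In the next three subsections we assume that
\begin{equation}\label{eq:hyp}
\Xi_\sF\in L^p(\cX)\qquad\text{for all }p<\infty .
\end{equation}
This is trivial for $\sD$. For $\sV$, it will be deduced in Section \ref{sub:proofflow} from the results for $\sD$.

\subsection{Estimates on correlations}

Fix a smooth probability density $\vartheta$ supported in $[-1,1]$, and set
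\[
S^\pm f(q)=\iint f(g_rn^\pm_xq)\,\vartheta(r)\vartheta(x)\,dr\,dx .
\]

\begin{lem}\label{lem:thick}
For $f_1,f_2\in L^2(\cX)$ and $u\ge0$,
\[
|\Cov(S^+f_1,(S^-f_2)\circ g_u)|\ll e^{-\kappa u}\|f_1\|_2\|f_2\|_2 .
\]
\end{lem}

\begin{proof}
We use the thickening argument of Margulis. Assume that $\|f_1\|_2=\|f_2\|_2=1$, and put
\[
f_1'=\int(S^+f_1)\circ n^-_y\,\vartheta(y)\,dy,\qquad f_2'=\int(S^-f_2)\circ n^+_y\,\vartheta(y)\,dy .
\]
The maps $(r,x,y)\mapsto g_rn_x^\pm n_y^\mp$ are diffeomorphisms onto open subsets of $G$. So $f_j'$ is the convolution of $f_j$ with a fixed element of $C_c^\infty(G)$, and its derivatives along $G$ are $O(1)$ in $L^2$.

We have $g_un^-_y=n^-_{e^{-2u}y}g_u$ and $\|(S^-f_2)\circ n^-_y-S^-f_2\|_2\ll|y|$. By invariance of the measure, replacing $S^+f_1$ with $f_1'$ therefore changes the covariance by $O(e^{-2u})$. Since $n_y^+g_u=g_un^+_{e^{-2u}y}$, replacing next $S^-f_2$ with $f_2'$ also changes it by $O(e^{-2u})$. Theorem \ref{thm:AR} now applies.
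\end{proof}

By \eqref{eq:defect} and \eqref{eq:hyp}, the function $t\mapsto\E\sF_t$ is additive up to a bounded error. It is therefore within a bounded distance of $\lim_k2^{-k}\E\sF_{2^kt}$, which is additive and $O(t)$. Thus there is $\lambda=\lambda_\sF\ge0$ with
\begin{equation}\label{eq:mean}
\E\sF_t=\lambda t+O(1).
\end{equation}
We write $G_t=\sF_t-\E\sF_t$.

\begin{lem}\label{lem:mixed}
Let $i,j\ge1$ be integers, $p=i+j$, and $s,t,u\ge0$. Put $m=1+\|G_s\|_p+\|G_t\|_p$. Then
\[
|\Cov(G_s^i\circ g_{-s},\,G_t^j\circ g_u)|\ll m^{p-1}+e^{-\kappa u}\|G_s^i\|_2\|G_t^j\|_2 .
\]
\end{lem}

\begin{proof}
Let $|r|,|x|\le1$. The matrices $g_{-s}(g_rn_x^+)g_s$ and $g_t(g_rn_x^-)g_{-t}$ are uniformly bounded. By \eqref{eq:lip}, the function $G_s\circ g_{-s}$ therefore changes by $O(1)$ under $g_rn_x^+$, and $G_t$ changes by $O(1)$ under $g_rn_x^-$. For $f_1=G_s^i\circ g_{-s}$ and $f_2=G_t^j$, this gives
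\[
\|f_1-S^+f_1\|_{p/i}\ll m^{i-1},\qquad\|f_2-S^-f_2\|_{p/j}\ll m^{j-1}.
\]
We also have $\|f_1\|_{p/i}\le m^i$ and $\|f_2\|_{p/j}\le m^j$. H\"older's inequality and Lemma \ref{lem:thick} give the claim.
\end{proof}

\subsection{Estimating the moments and the cumulants}

\begin{prop}\label{prop:cum}
Assume \eqref{eq:hyp}. There is $\sigma=\sigma_\sF\ge0$ such that, for $t\ge2$:
\begin{enumerate}
\item $\|G_t\|_p\ll\sqrt t$ for every $p<\infty$;
\item $\E G_t^2=\sigma^2t+O(\sqrt t\log t)$;
\item the cumulants of order $r\ge3$ satisfy $|\Cum_r(G_t)|\ll t^{(r-1)/2}\log^2t$.
\end{enumerate}
Moreover, if $\sigma=0$, then $\sup_t\|G_t\|_2<\infty$.
\end{prop}

\begin{proof}
By \eqref{eq:lip}, we have $G_t\circ g_u=G_t+O(1+u)$. So \eqref{eq:defect} gives
\begin{equation}\label{eq:split}
\|G_{s+t}\circ g_{-s}-G_s\circ g_{-s}-G_t\circ g_u\|_p\ll1+u .
\end{equation}
First take $p=2$, $s=t$ and $u=\kappa^{-1}\log m$. Then \eqref{eq:split} and Lemma \ref{lem:mixed} yield
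\begin{equation}\label{eq:sd}
\|G_{2t}\|_2=\sqrt2\,\|G_t\|_2+O\big(\log(2+\|G_t\|_2)\big).
\end{equation}
Since $|G_t|\ll1+t$, dyadic iteration gives $\|G_t\|_2\ll\sqrt t$.

Next let $p\ge2$ be an integer, let $s,t\le n$ with $n\ge2$, and take $u=p\kappa^{-1}\log n$. We expand the $p$-th power of $G_s\circ g_{-s}+G_t\circ g_u$. Lemma \ref{lem:mixed} and \eqref{eq:split} give
\begin{equation}\label{eq:mom}
\E G_{s+t}^p=\sum_{i=0}^p\binom pi\E G_s^i\;\E G_t^{p-i}+O\big((m+\log n)^{p-1}\log n\big).
\end{equation}
Suppose that $p\ge4$ is even and that (1) holds for $p-2$. Take $s=t=n$. The terms $i=1$ and $i=p-1$ vanish. Applying Young's inequality to the error term, we obtain
\[
\E G_{2t}^p\le3\,\E G_t^p+O(t^{p/2}).
\]
As $3<2^{p/2}$, iteration proves (1).

The error in \eqref{eq:mom} is now $O(n^{(p-1)/2}\log n)$. For $p=2$, it follows that $\lim_k2^{-k}\E G_{2^kt}^2$ exists and differs from $\E G_t^2$ by $O(\sqrt t\log t)$. This limit is additive in $t$ and non-negative, hence linear. This proves (2).

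For $s=t$, the sum in \eqref{eq:mom} is the $p$-th moment of the sum of two independent copies of $G_t$. Cumulants are additive on independent variables, and $\Cum_r$ is a polynomial in the moments which is homogeneous of weight $r$. Therefore
\[
\Cum_r(G_{2t})=2\Cum_r(G_t)+O(t^{(r-1)/2}\log t),
\]
and (3) follows by iteration.

Finally, suppose that $\|G_t\|_2$ is unbounded. Choose $t_0$ with $\|G_{t_0}\|_2$ large, and put $y_k=\|G_{2^kt_0}\|_2$. By \eqref{eq:sd} and induction,
\[
y_{k+1}\ge\sqrt2\,y_k(1-y_k^{-1/2})\ge\tfrac65y_k .
\]
Hence $\sum_ky_k^{-1/2}<\infty$, so $2^{-k/2}y_k$ stays away from $0$ and $\sigma>0$.
\end{proof}

\subsection{Positivity of the variance}

\begin{prop}\label{prop:pos}
Assume \eqref{eq:hyp}. Then $\sigma_\sF>0$.
\end{prop}

\begin{proof}
Suppose that $\sigma=0$, so that $\sup_t\|G_t\|_2<\infty$. We shall show that
\begin{equation}\label{eq:absurd}
\sF(X,Y)=\lambda\,d(X,Y)+O(1)\qquad\text{for all }X,Y\in\cT .
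\end{equation}
This is impossible. Both functions are unbounded, $\sV$ by (V4), so \eqref{eq:absurd} forces $\lambda>0$. On the other hand, each of them is bounded along some sequence $(X,Y_n)$ with $d(X,Y_n)\to\infty$. For $\sD$, take the orbit of $X$ under a Dehn twist. For $\sV$, use (V1) and the incompleteness of the Weil--Petersson metric \cite{Wol}.

\medskip
\noindent\textbf{Case 1: $\sF=\sD$.}
Let $f$ be a weak limit point in $L^2$ of $T^{-1}\int_0^T(\sD_t-\lambda t)\,dt$ as $T\to\infty$. Pointwise bounds pass to weak limits. So \eqref{eq:Dadd} and \eqref{eq:lip} give, for each $s\ge0$ and each $|x|\le1$,
\begin{equation}\label{eq:cobound}
|f-f\circ g_s-(\sD_s-\lambda s)|\le B,\qquad|f\circ n_x^--f|\ll1
\end{equation}
almost everywhere. The symmetry of $\sD$ gives $\sD_s(wg_sq)=\sD_s(q)$. Comparing the first bound in \eqref{eq:cobound} at $q$ and at $wg_sq$, we see that $U=f+f\circ w$ satisfies $|U-U\circ g_s|\le2B$ for every $s\ge0$. By mixing, $U$ is essentially bounded. Hence, for $|x|\le1$,
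\[
f(n_x^+q)=-f(n^-_{-x}wq)+O(1)=-f(wq)+O(1)=f(q)+O(1).
\]
Since $w=n^+_{-1}n^-_1n^+_{-1}$, the function $f-f\circ w$ is essentially bounded too, and therefore so is $f$. By \eqref{eq:cobound}, $\sD_s=\lambda s+O(1)$ almost everywhere, uniformly in $s$. As $\mu_\cX$ has full support, \eqref{eq:lip} gives \eqref{eq:absurd}.

\medskip
\noindent\textbf{Case 2: $\sF=\sV$.}
Let $\mathbb D=\SO(2)\backslash G$ be the hyperbolic disc, with origin $o$. The Teichm\"uller disc $\iota_q:oa\mapsto\pi(aq)$ is an isometric and holomorphic map from $\mathbb D$ to $\cT$. For $x,y\in\mathbb D$, let $W(x,y)\in L^2(\cX)$ be the function $q\mapsto\sV(\iota_qx,\iota_qy)$ minus its mean. Then $W$ is symmetric and Lipschitz, $W(x,x)=0$, and
\[
W(xa,ya)=W(x,y)\circ a\qquad(a\in G).
\]
In particular $\|W(x,y)\|_2=\|G_{d(x,y)}\|_2$ is bounded.

For $\xi\in\partial\mathbb D$, let $\xi(s)$ be the ray from $o$ to $\xi$. We claim that, for $\xi\ne\xi'$,
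\begin{equation}\label{eq:weak}
W_T:=\frac1{T^2}\int_T^{2T}\!\!\int_T^{2T}W(\xi(s),\xi'(t))\,ds\,dt\longrightarrow0\quad\text{weakly}.
\end{equation}
This is a form of double ergodicity with coefficients \cite{BM}. The two rays are asymptotic to the two ends of a geodesic $r\mapsto og_ra$. Composition with $a^{-1}g_ra$ thus replaces $(s,t)$ with $(s-r,t+r)$ in the integrand, up to an error tending to $0$. Hence $\|W_T\circ(a^{-1}g_ra)-W_T\|_2\to0$. Every weak limit point of $W_T$ is invariant under an ergodic flow and has mean zero, which proves \eqref{eq:weak}.

Fix $f\in L^2(\cX)$ and put
\[
\omega(x,y)=\langle W(x,y),f\rangle,\qquad J(x,y)=\omega(x,y)-\omega(x,o)-\omega(o,y).
\]
By (V3), $J$ is harmonic in each variable. It vanishes if $x=o$ or $y=o$. Let $p_s(x,\xi)$ be the Poisson kernel of the disc of radius $s$ about $o$, relative to the normalized angle. For $s,t>d(o,x)$, we obtain
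\[
J(x,x)=\iint(p_s(x,\xi)-1)(p_t(x,\xi')-1)\,\omega(\xi(s),\xi'(t))\,d\xi\,d\xi'.
\]
Here we could replace $J$ with $\omega$ under the integral because $p_s-1$ has mean zero. As $s\to\infty$, the kernel $p_s(x,\cdot)$ converges uniformly. We average over $s,t\in[T,2T]$ and use \eqref{eq:weak} and dominated convergence, which gives $J(x,x)=0$. But $J(x,x)=-2\omega(o,x)$ and $f$ is arbitrary, so $W(o,x)=0$. The continuous function $\sV_t$ is therefore constant for each $t$, and \eqref{eq:mean} gives \eqref{eq:absurd}.
\end{proof}

\subsection{Proof of the CLT along geodesics}\label{sub:proofflow}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Assume first \eqref{eq:hyp}. By Propositions \ref{prop:cum} and \ref{prop:pos}, the variance of $G_t/\sqrt t$ tends to $\sigma^2>0$ and all its higher cumulants tend to $0$. The criterion of Fr\'echet and Shohat \cite{FS} and \eqref{eq:mean} give the convergence to $\Norm_\sigma$. Since $\sF$ is bounded below and $\sigma>0$, we cannot have $\lambda=0$.

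Proposition \ref{prop:cum}(1) gives $\mu_\cX(|G_n|>n^{1/2+\varepsilon})\ll n^{-p\varepsilon}$ for every $p$. The almost sure estimate follows from the Borel--Cantelli lemma and \eqref{eq:lip}.

This proves the theorem for $\sD$. It also shows that, for every $k$,
\begin{equation}\label{eq:slow}
\mu_\cX(\sD_t<\lambda_\sD t/2)\ll_kt^{-k}.
\end{equation}
Hence $\|e^{-c\sD_t}\|_p\ll(1+t)^{-2}$, and $Z\in L^p(\cX)$ for all $p<\infty$. So \eqref{eq:hyp} holds for $\sV$, and the theorem follows for $\sV$ as well.
\end{proof}

\section{CLT for counting mapping classes and simple closed curves}\label{sec:count}

We now transfer Theorem \ref{thm:flow} to the three counting problems. Fix $X_0\in\cT$ and $\sF\in\{\sD,\sV\}$, and write $\lambda=\lambda_\sF$ and $\sigma=\sigma_\sF$. For a pseudo-Anosov element $\phi$, put
\[
\overline\sF(\phi)=\lim_{n\to\infty}\sF(X_0,\phi^nX_0)/n,
\]
so that $\overline\sD(\phi)=\tau(\phi)$ and $\overline\sV(\phi)=\vol(M_\phi)$.

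\begin{thm}\label{thm:count}
As $R,L\to\infty$, each of the following converges in distribution to $\Norm_\sigma$:
\begin{enumerate}
\item $(\overline\sF(\phi)-\lambda\ell(\phi))/\sqrt{\ell(\phi)}$, for $[\phi]$ uniform in $\cP(R)$;
\item $(d_\cC(\gamma_0,\gamma)-\lambda\log L)/\sqrt{\log L}$, for $\sF=\sD$ and $\gamma$ uniform among the curves in $\Gamma\gamma_0$ of length at most $L$ on $X_0$;
\item $(\sF(X_0,\phi X_0)-\lambda R)/\sqrt R$, for $\phi$ uniform subject to $d(X_0,\phi X_0)\le R$.
\end{enumerate}
\end{thm}

Throughout, $H:\R\to[0,1]$ is a Lipschitz function and $\langle H\rangle$ is its integral against $\Norm_\sigma$. Constants may now depend on $X_0$ and on the test functions.

\subsection{Independence from the endpoints}

The following argument goes back to Eagleson \cite{Eag}; see \cite{AHF} for general statements.

\begin{lem}\label{lem:mixCLT}
For bounded measurable functions $f,f'$ on $\cX$,
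\[
I_t(f,f'):=\E\Big[f\cdot H\Big(\frac{\sF_t-\lambda t}{\sqrt t}\Big)\cdot f'\circ g_t\Big]\longrightarrow\langle H\rangle\,\E f\;\E f'.
\]
\end{lem}

\begin{proof}
Let $x$ range over a bounded interval. Under $n_x^-$, the middle factor changes by $O(t^{-1/2})$ and $f'\circ g_t$ changes by $o(1)$ in $L^2$. Thus $I_t(f\circ n_x^-,f')=I_t(f,f')+o(1)$. Averaging over long intervals and using the mean ergodic theorem, we get $I_t(f,f')=\E f\cdot I_t(1,f')+o(1)$. In the same way $I_t(1,f'\circ g_x)=I_t(1,f')+o(1)$, so that $I_t(1,f')=\E f'\cdot I_t(1,1)+o(1)$. Theorem \ref{thm:flow} finishes the proof.
\end{proof}

Let $\mu$ be the lift of $\mu_\cX$ to $\cQ^1$, so that $\int f\,d\mu=\E\sum_{\phi\in\Gamma}f\circ\phi$. We say that a family of weights $H_t:\Gamma\to[0,1]$ \emph{has mean $\theta$} if, for all $f,f'\in C_c(\cQ^1)$,
\begin{equation}\label{eq:weights}
\sum_{\phi\in\Gamma}H_t(\phi)\int f(q)f'(\phi^{-1}g_tq)\,d\mu(q)\longrightarrow\theta\int f\,d\mu\int f'\,d\mu .
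\end{equation}
If the integrand is nonzero at $q$, then $\pi q$ is within a bounded distance of $X_0$, and $\pi g_tq$ is within a bounded distance of $\phi X_0$. In that case
\begin{equation}\label{eq:near}
d(X_0,\phi X_0)=t+O(1),\qquad\sF(X_0,\phi X_0)=\sF_t(q)+O(1).
\end{equation}
Lemma \ref{lem:mixCLT} therefore shows that the weights
\[
H^0_t(\phi):=H\Big(\frac{\sF(X_0,\phi X_0)-\lambda t}{\sqrt t}\Big)
\]
have mean $\langle H\rangle$.

\subsection{Mapping classes as maps of measured foliations}

We include $0$ in $\MF$, write $\MF^*=\MF\setminus\{0\}$, and denote the intersection number by $i$. Nonzero quadratic differentials are identified with the open set of filling pairs $(\alpha,\beta)\in\MF\times\MF$ \cite{GM}. The area of $(\alpha,\beta)$ is $i(\alpha,\beta)$, and $g_t(\alpha,\beta)=(e^t\alpha,e^{-t}\beta)$.

The measure $\nu$ is homogeneous of degree $h$. For $\alpha\ne0$, define a measure $\mu_\alpha$ on $\{\beta:i(\alpha,\beta)=1\}$ by $d\nu(e^y\beta)=e^{hy}dy\,d\mu_\alpha(\beta)$. With a suitable normalization of $\nu$, we have \cite[Section 2.2]{ABEM}
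\begin{equation}\label{eq:product}
d\mu=d\nu(\alpha)\,d\mu_\alpha(\beta)=d\nu(\beta)\,d\mu_\beta(\alpha).
\end{equation}
Almost every $\alpha$ is minimal and uniquely ergodic \cite{Mas,Vee}. For such $\alpha$, only the multiples of $\alpha$ have zero intersection number with $\alpha$ \cite{Ree}.

Let $|\alpha|$ be the square root of the extremal length of $\alpha$ on $X_0$. By \cite{GM} and Kerckhoff's formula \cite{Ker},
\begin{equation}\label{eq:Ker}
|\alpha|=\max_{|\beta|=1}i(\alpha,\beta),\qquad e^{d(X_0,\phi X_0)}=\max_{|\alpha|=1}|\phi\alpha| .
\end{equation}

Let $\cE$ be the set of continuous homogeneous maps $A:\MF\to\MF$ for which there is another such map $A^*$, necessarily unique, with $i(A\alpha,\beta)=i(\alpha,A^*\beta)$. We give $\cE$ the compact-open topology and put $\|A\|=\max_{|\alpha|=1}|A\alpha|$. By \eqref{eq:Ker}, $\|A^*\|=\|A\|$.

The sets $\{\|A\|\le C\}$ are compact. Indeed, $\MF$ embeds properly in a Euclidean space by means of finitely many functions $i(\cdot,\gamma_j)$. The coordinates $i(A\alpha,\gamma_j)=i(\alpha,A^*\gamma_j)$ are equicontinuous in $\alpha$, since $A^*\gamma_j$ stays in a compact set. So the Arzel\`a--Ascoli theorem applies to $A$, and likewise to $A^*$. This also shows that $A\mapsto A^*$ is continuous.

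The space $\cE^*=\cE\setminus\{0\}$ contains the maps $e^{-t}\phi$, whose adjoints are $e^{-t}\phi^{-1}$. It also contains the closed set $\cR$ of \emph{rank one maps}
\[
a\otimes b:\alpha\mapsto i(\alpha,b)\,a\qquad(a,b\in\MF^*),
\]
and $(a\otimes b)^*=b\otimes a$. The set $\cR$ is the quotient of $\MF^*\times\MF^*$ by the free and proper flow $(a,b)\mapsto(e^xa,e^{-x}b)$, which preserves $\nu\times\nu$. For $k\in C_c(\MF^*\times\MF^*)$, put
\[
k^\flat(a\otimes b)=\int_\R k(e^xa,e^{-x}b)\,dx .
\]
Every element of $C_c(\cR)$ has this form. We define the measure $\mathsf M$ on $\cR$ by $\int k^\flat d\mathsf M=\iint k\,d\nu\,d\nu$.

\subsection{Weighted equidistribution}

Fix a non-negative $\chi\in C_c(\R)$ with $\int\chi(s)e^{hs}ds=1$. For $f\in C_c(\cQ^1)$, let $\tilde f(\alpha,\beta)=f(\alpha,\beta/i(\alpha,\beta))$ on filling pairs and $\tilde f=0$ elsewhere. Put
\[
f^+(\alpha)=\int f(\alpha,\beta)\,d\mu_\alpha(\beta)=\int\tilde f(\alpha,\beta)\,\chi(\log i(\alpha,\beta))\,d\nu(\beta),
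\]
and similarly $f^-(\beta)=\int f(\alpha,\beta)\,d\mu_\beta(\alpha)$. These functions lie in $C_c(\MF^*)$ and have integral $\int f\,d\mu$. Every $k\in C_c(\MF^*)$ is of the form $f^+$: choose $f_0\ge0$ with $f_0^+>0$ on $\supp k$, and multiply it by $k(\alpha)/f_0^+(\alpha)$. The same holds for $f^-$.

Given $f,f'\in C_c(\cQ^1)$ and $A\in\cE$, define
\begin{equation}\label{eq:Psi}
\Psi_A(\alpha)=\int\tilde f(A\alpha,\beta)\,\tilde f'(\alpha,A^*\beta)\,\chi(\log i(A\alpha,\beta))\,d\nu(\beta),\qquad\Phi(A)=\int\Psi_A\,d\nu .
\end{equation}
Since $i(A\alpha,\beta)=i(\alpha,A^*\beta)$, the integrand is jointly continuous in $(A,\alpha,\beta)$. It vanishes unless $(\alpha,\beta)$ lies in a compact set independent of $A$. In particular $\Phi$ is continuous. By \eqref{eq:product} and the substitution $\alpha\mapsto e^{-t}\phi\alpha$,
\begin{equation}\label{eq:unfold}
\int f(q)f'(\phi^{-1}g_tq)\,d\mu(q)=e^{-ht}\,\Phi(e^{-t}\phi).
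\end{equation}

\begin{prop}\label{prop:weighted}
If the weights $H_t$ have mean $\theta$, then, vaguely on $\cE^*$,
\[
e^{-ht}\sum_{\phi\in\Gamma}H_t(\phi)\,\delta_{e^{-t}\phi}\longrightarrow\theta\,\mathsf M .
\]
\end{prop}

\begin{proof}
By Theorem \ref{thm:ABEM} and \eqref{eq:Ker},
\begin{equation}\label{eq:mass}
e^{-ht}\,|\{\phi:\|e^{-t}\phi\|\le r\}|\ll r^h\qquad(r>0).
\end{equation}
So it is enough to identify an arbitrary vague limit point $\mathsf M'$.

We first show that $\mathsf M'$ is carried by $\cR$. Let $(\alpha_\phi,\beta_\phi)\in\cQ^1$ be the initial direction of $[X_0,\phi X_0]$, so that $|\alpha_\phi|=1$ and $|\phi^{-1}\alpha_\phi|=e^{-d(X_0,\phi X_0)}\le1$. Fix $r$. Along a further subsequence, the measures
\[
e^{-ht}\sum_{\|e^{-t}\phi\|\le r}\delta_{(e^{-t}\phi,\,\alpha_\phi)}
\]
converge weakly, and the first marginal of the limit dominates $\mathsf M'$ on $\{\|A\|<r\}$. The limit is supported on the pairs $(A,\alpha)$ with $A^*\alpha=0$. By Theorem \ref{thm:ABEM}, $\alpha$ is minimal and uniquely ergodic for almost every such pair. Then $i(A\gamma,\alpha)=0$ forces $A\gamma$ to be a multiple of $\alpha$, for every $\gamma\in\MF$. If $i(\alpha,\beta)=1$, the multiple is $i(A\gamma,\beta)=i(\gamma,A^*\beta)$. Hence $A=\alpha\otimes A^*\beta$, as required.

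Next we compute $\Phi(a\otimes b)$. In \eqref{eq:Psi}, write $\alpha=e^x\alpha_1$ and $\beta=e^y\beta_1$ with $i(\alpha_1,b)=i(a,\beta_1)=1$. The integrand becomes
\[
f(e^xa,e^{-x}\beta_1)\,f'(e^x\alpha_1,e^{-x}b)\,\chi(x+y),
\]
and the measure becomes $e^{h(x+y)}dx\,dy\,d\mu_b(\alpha_1)\,d\mu_a(\beta_1)$. The integrals over $y$, $\beta_1$ and $\alpha_1$ give $1$, $e^{hx}f^+(e^xa)$ and $e^{-hx}f'^-(e^{-x}b)$ respectively. Thus $\Phi=k^\flat$ on $\cR$, where $k(a,b)=f^+(a)f'^-(b)$.

By \eqref{eq:near}, we can multiply $\Phi$ by a compactly supported function of $\log\|A\|$ without changing it on $\cR$ or at any point $e^{-t}\phi$ with $t\ge0$. Then \eqref{eq:unfold} and \eqref{eq:weights} give $\int k^\flat d\mathsf M'=\theta\iint k\,d\nu\,d\nu$. Since $f^+$ and $f'^-$ are arbitrary in $C_c(\MF^*)$, this identity extends to all $k$. Hence $\mathsf M'=\theta\mathsf M$.
\end{proof}

\subsection{Approximation of closed geodesics}

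The \emph{axis} of a pseudo-Anosov element $\phi$ is the flow line in $\cQ^1$ on which $\phi q=g_{\ell(\phi)}q$. As in \cite{Ham}, we locate it with a fixed point argument on projective measured foliations.

\begin{lem}\label{lem:closing}
Suppose that $t_n\to\infty$ and $e^{-t_n}\phi_n\to a\otimes b$, where $(a,b)$ is filling. Then $\phi_n$ is pseudo-Anosov for large $n$, and $\ell(\phi_n)-t_n\to\log i(a,b)$. Moreover, there are points $q_n$ on the axis of $\phi_n$ with $q_n\to(a,b/i(a,b))$.
\end{lem}

\begin{proof}
Put $A_n=e^{-t_n}\phi_n$. In the sphere of projective measured foliations, choose a closed ball around $[a]$ on which $i(\cdot,b)>0$. On this ball, $\phi_n$ converges uniformly to the constant map $[a]$. For large $n$, Brouwer's theorem gives $\alpha_n\to a$ with $A_n\alpha_n=r_n\alpha_n$, and $r_n\to i(a,b)$. In the same way we find $\beta_n\to b$ with $A_n^*\beta_n=r_n'\beta_n$.

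For large $n$ the pair $(\alpha_n,\beta_n)$ is filling, and $i(A_n\alpha_n,\beta_n)=i(\alpha_n,A_n^*\beta_n)$ gives $r_n=r_n'$. So $\phi_n$ multiplies $\alpha_n$ by $e^{t_n}r_n>1$ and divides $\beta_n$ by the same factor. This proves all the claims.
\end{proof}

Fix a compact set $\mathcal K\subset\cQ^1$. We call $\phi$ \emph{$t$-exceptional} if it is pseudo-Anosov, its axis meets $\mathcal K$, and
\[
|\overline\sF(\phi)-\sF(X_0,\phi X_0)|>t^{4/9}.
\]
Put $H^1_t(\phi)=0$ if $\phi$ is $t$-exceptional, and $H_t^1(\phi)=H_t^0(\phi)$ otherwise.

We shall use the fellow travelling theorem of Rafi \cite[Theorem 7.1]{Raf}. It concerns two Teichm\"uller segments whose endpoints lie in a fixed thick part. If corresponding endpoints are within a fixed distance, then the parametrized segments stay within a bounded distance of each other.

\begin{lem}\label{lem:exc}
The weights $H_t^1$ have mean $\langle H\rangle$.
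\end{lem}

\begin{proof}
Let $q_\phi\in\mathcal K$ lie on the axis of $\phi$, and write $\ell=\ell(\phi)$. The image of $q_\phi$ in $\cX$ is fixed by $g_\ell$. So \eqref{eq:defect} gives $|\sF_{n\ell}(q_\phi)-n\sF_\ell(q_\phi)|\le n\,\Xi_\sF(q_\phi)$, and therefore
\begin{equation}\label{eq:stable}
|\overline\sF(\phi)-\sF(X_0,\phi X_0)|\le\Xi_\sF(q_\phi)+O(1).
\end{equation}
For $\sF=\sD$, there are thus no exceptional elements once $t$ is large.

Let $\sF=\sV$. Fix $f,f'$ in \eqref{eq:weights} and put $t_0=t^{1/5}$. Call $q$ \emph{good} if $\sD_{t_0}(q)$ and $\sD_{t_0}(wg_tq)$ are both at least $\lambda_\sD t_0/2$. By \eqref{eq:slow}, the points that are not good contribute $o(1)$ to \eqref{eq:weights}. Suppose now that $q$ is good, that $f(q)f'(\phi^{-1}g_tq)\ne0$, and that $q_\phi\in\mathcal K$ lies on the axis of $\phi$. It suffices to show that $\phi$ is not $t$-exceptional when $t$ is large.

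Rafi's theorem applies to the segments $\pi g_{[0,t]}q$ and $\pi g_{[0,\ell]}q_\phi$, and $\ell=t+O(1)$. Hence $\sD_{t_0}(q_\phi)$ and $\sD_{t_0}(wq_\phi)=\sD_{t_0}(wg_\ell q_\phi)$ are at least $\lambda_\sD t_0/2-O(1)$. Put $m=\lambda_\sD t_0/3$. For large $t$, \eqref{eq:Dadd} and periodicity give $\sD_s(q_\phi)\ge m$ for $s\ge t_0$, and $\sD_s(q_\phi)\ge nm$ for $s\ge n\ell$. Consequently
\[
Z(q_\phi)\le t_0+\ell e^{-cm}+\ell\sum_{n\ge1}e^{-cnm}\le2t_0 .
\]
The same bound holds for $Z(wq_\phi)$. By \eqref{eq:Xi}, the right side of \eqref{eq:stable} is $O(t^{2/5})$, which is less than $t^{4/9}$ for large $t$.
\end{proof}

\subsection{Proof of the CLT for the counting problems}

\begin{proof}[Proof of Theorem \ref{thm:count}]
We begin with part (3). The measure $\mathsf M$ is nonzero and homogeneous of degree $h$. By Proposition \ref{prop:weighted} for the constant weight $1$ and \eqref{eq:mass}, we have $\mathsf M(\|A\|\le r)=c_2r^h$ with $0<c_2<\infty$. So the set $\{\|A\|=1\}$ is null, and \eqref{eq:mass} controls the mass near $0$. Proposition \ref{prop:weighted} then gives
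\[
e^{-hR}\sum_{d(X_0,\phi X_0)\le R}H^0_R(\phi)\longrightarrow c_2\langle H\rangle .
\]
Dividing by the same formula for $H=1$ proves (3).

For the other two parts, it suffices to show that the lower limit of the average of $H$ is at least $\langle H\rangle$, since we can then apply this to $1-H$. We use a non-negative function $P\in C_c(\cQ^1)$ with
\begin{equation}\label{eq:P}
\sum_{\phi\in\Gamma}P\circ\phi\le1 .
\end{equation}
By proper discontinuity, $\int P\,d\mu$ can be taken arbitrarily close to $1$.

\medskip
\noindent\textbf{Pseudo-Anosov classes.}
Let $\rho\in C_c((-\infty,0))$ with $0\le\rho\le1$, and take $\mathcal K=\supp P$. If $\phi$ is pseudo-Anosov and $q_\phi$ lies on its axis, put
\[
\Theta_t(\phi)=\rho(\ell(\phi)-t)\int_\R P(g_xq_\phi)\,dx,\qquad\mathsf N(\phi)=\frac{\overline\sF(\phi)-\lambda\ell(\phi)}{\sqrt{\ell(\phi)}} .
\]
Put $\Theta_t(\phi)=0$ otherwise. The functions $\Theta_t$ are uniformly bounded. If $\Theta_t(\phi)\ne0$, then $\ell(\phi)$ and $d(X_0,\phi X_0)$ are both $t+O(1)$. There are $O(e^{ht})$ such elements, and they satisfy $H(\mathsf N(\phi))\ge H_t^1(\phi)-o(1)$ uniformly.

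The centralizer of $\phi$ contains $\langle\phi\rangle$. Hence \eqref{eq:P} gives
\[
\sum_{\phi'\in[\phi]}\int_\R P(g_xq_{\phi'})\,dx\le\sum_{\psi\in\Gamma}\int_0^{\ell(\phi)}P(\psi g_xq_\phi)\,dx\le\ell(\phi).
\]
It follows that
\begin{equation}\label{eq:lower}
te^{-ht}\sum_{[\phi]\in\cP(t)}H(\mathsf N(\phi))\ge e^{-ht}\sum_{\phi\in\Gamma}\Theta_t(\phi)H_t^1(\phi)-o(1).
\end{equation}

Let $k(a,b)=\tilde P(a,b)\rho(\log i(a,b))$, and extend $k^\flat$ to a non-negative function $\Theta\in C_c(\cE^*)$. Suppose that $t_n\to\infty$ and $e^{-t_n}\phi_n\to a\otimes b\in\cR$. Then
\[
\liminf_n\Theta_{t_n}(\phi_n)\ge\Theta(a\otimes b).
\]
This follows from Lemma \ref{lem:closing} and Fatou's lemma if $(a,b)$ is filling, and otherwise the right side is $0$. Let $\varepsilon>0$. By compactness, $\Theta_t(\phi)\ge\Theta(e^{-t}\phi)-\varepsilon$ whenever $t$ is large and $e^{-t}\phi$ lies in a small neighborhood of $\cR\cap\supp\Theta$. We cut off $\Theta$ outside this neighborhood without changing it on $\cR$, apply Proposition \ref{prop:weighted} and Lemma \ref{lem:exc}, and let $\varepsilon\to0$. The lower limit of the right side of \eqref{eq:lower} is then at least
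\[
\langle H\rangle\iint k\,d\nu\,d\nu=\langle H\rangle\int P\,d\mu\int\rho(s)e^{hs}\,ds .
\]
This can be made arbitrarily close to $\langle H\rangle/h$. By Theorem \ref{thm:EM}, $te^{-ht}|\cP(t)|\to1/h$. This proves (1).

\medskip
\noindent\textbf{Simple closed curves.}
Now $\sF=\sD$. Let $\mathcal U\subset\MF^*$ be the set of foliations of hyperbolic length less than $1$ on $X_0$. Take $k\in C_c(\mathcal U)$ with $0\le k\le1$, and write $k=f^+$ with $f\ge0$. Define $\Psi_A$ and $\Phi$ by \eqref{eq:Psi} with $f'=P$.

Fix $K>0$ and put $t=\log L-K$. For $A=e^{-t}\phi$ and $\alpha=e^{-K}\phi^{-1}\gamma$, we have $A\alpha=\gamma/L$ and $(\alpha,A^*\beta)=\phi^{-1}g_t(\gamma/L,\beta)$. Inserting \eqref{eq:P} into the integral that defines $f^+$, we find
\begin{equation}\label{eq:cover}
k(\gamma/L)\ge\sum_{\phi\in\Gamma}\Psi_{e^{-t}\phi}(e^{-K}\phi^{-1}\gamma).
\end{equation}
By \eqref{eq:near}, only elements with $\|e^{-t}\phi\|\le C$ contribute, where $C$ does not depend on $K$. There are $O(e^{ht})$ of them. The functions $\Psi_A$ with $\|A\|\le C$ have a common compact support and form a compact set for the uniform norm. Theorem \ref{thm:Mir} therefore gives
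\[
\varepsilon_K:=\sup_{\|A\|\le C}\Big|\int\Psi_A\,d\nu_{e^K}-c_0\Phi(A)\Big|\longrightarrow0\qquad\text{as }K\to\infty .
\]

If a term of \eqref{eq:cover} is nonzero, then $\phi^{-1}\gamma$ lies in a finite set of curves independent of $L$. Hence $d_\cC(\gamma_0,\gamma)=\sD(X_0,\phi X_0)+O_K(1)$. As $L\to\infty$ with $K$ fixed, we obtain
\begin{align*}
L^{-h}\sum_{\gamma\in\Gamma\gamma_0}k(\gamma/L)\,&H\Big(\frac{d_\cC(\gamma_0,\gamma)-\lambda\log L}{\sqrt{\log L}}\Big)\\
&\ge e^{-ht}\sum_{\phi\in\Gamma}H_t^0(\phi)\int\Psi_{e^{-t}\phi}\,d\nu_{e^K}-o(1)\\
&\ge c_0e^{-ht}\sum_{\phi\in\Gamma}H^0_t(\phi)\,\Phi(e^{-t}\phi)-O(\varepsilon_K)-o(1).
\end{align*}
By \eqref{eq:unfold} and \eqref{eq:weights}, the main term tends to $c_0\langle H\rangle\int k\,d\nu\int P\,d\mu$. We let $K\to\infty$, then $\int P\,d\mu\to1$, and finally $\int k\,d\nu\to\nu(\mathcal U)$. By Theorem \ref{thm:Mir}, the number of curves in $\Gamma\gamma_0$ of length at most $L$ is asymptotic to $c_0\nu(\mathcal U)L^h$. So the lower limit of the average of $H$ is at least $\langle H\rangle$, which proves (2).
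\end{proof}

\end{document}
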